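# Recovering nearly round ellipsoids from the Laplace spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every ellipsoid in $\mathbb R^3$ which is close enough to a sphere is determined by its Laplace spectrum among all closed Riemannian manifolds. The three axes may be distinct, and nothing is assumed about the competing manifold. The proof expands analytic functions in squares of eigenfunctions and uses the determinant method to show that few eigenvalues collide.

## 1. Introduction

Which closed surfaces can be recognized from the eigenvalues of their Laplacian? Some cannot, as Vignéras' hyperbolic examples show [V]. The round sphere can, because the heat trace gives the area, $\int K$ and $\int K^2$, where $K$ is the Gauss curvature. The next case to consider is the following.

**Question 1.1.** Is an ellipsoid determined by its spectrum among all closed Riemannian manifolds?

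The classical positive results on $S^2$ compare two metrics which are both assumed to be $S^1$-invariant. Brüning and Heintze [BH] treated mirror symmetric surfaces of revolution, and Zelditch [Z] treated generic simple analytic ones. Dryden, Macedo and Sena-Dias [DMS] recovered smooth single well metrics from the spectrum together with the weights of the circle action. Zelditch raised the problem of removing the symmetry hypothesis on the second metric, noting that the round metric was the only one on $S^2$ known to be spectrally determined. For plane domains, the analogue of Question 1.1 has the following answer.

**Theorem 1.2** [HZ]. *An ellipse of small eccentricity is determined by its Dirichlet spectrum among all smooth plane domains.*

Koval [K] has since proved a local version for almost every ellipse. Our main result is the counterpart of Theorem 1.2 for closed surfaces.

**Theorem 1.3.** *There is $\epsilon_0>0$ with the following property. Let $\Sigma\subset\mathbb R^3$ be an ellipsoid with semi-axes $a_1\le a_2\le a_3\le(1+\epsilon_0)a_1$. Then every closed smooth Riemannian manifold whose Laplacian on functions has the same eigenvalues as that of $\Sigma$, with multiplicities, is isometric to $\Sigma$.*

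An ellipsoid with distinct axes has no circle action, so the reductions in [BH, Z, DMS] are unavailable. The proof of Theorem 1.2 rests on the rigidity of integrable billiards, and we use no analogue of that.

Instead, let $u$ be the difference between the area forms of two isospectral metrics in one conformal class. Invariance of $\int K^2$ bounds $\|u\|^2$ by the pairing of $u$ with $\Delta K-K^2$. Invariance of an isolated eigenvalue makes the pairing of $u$ with the squared eigenfunction quadratically small. We expand $\Delta K-K^2$ in squares of eigenfunctions and obtain $\|u\|^2\le o(1)\|u\|^2$. This scheme is modelled on Arnold's energy–Casimir method [A].

The expansion adapts Borg's use of squared eigenfunctions [B]. It also draws on Hermite's product solution of Lamé's equation [WW, Ch. XXIII], two-parameter orthogonality [At], and the recursion of [GD]. The main obstacle is that high eigenvalue clusters overlap, so that eigenvalues need not be isolated. We show that the squares are highly redundant and that collisions are rare. For the latter we use the determinant method of Bombieri and Pila [BP], iterated as in [PW] and [BN].

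Our $\epsilon_0$ is not effective, and we do not answer Question 1.1 for large eccentricity.

In §2 we separate variables, and in §3 we prove the expansion. Collisions are counted in §4. Section 5 contains the proof of Theorem 1.3.

## 2. Separation of variables

Up to scaling, every ellipsoid is the unit sphere with the metric
$$g=\sum_i(1+\epsilon e_i)\,dx_i^2,\qquad (e_1,e_2,e_3)=(0,\kappa,1),\qquad 0\le\kappa\le\tfrac12,$$
where $\epsilon$ has either sign. We assume $\kappa>0$ until §5. The letter $A$ denotes large constants, independent of $\epsilon$, $\kappa$, $\ell$ and the radii $r,R$ below. We write $\|f\|_r$ for the supremum on the disc or bidisc of radius $r$.

Introduce coordinates $e_1\le z_1\le e_2\le z_2\le e_3$ on each octant by $x_i^2=(z_1-e_i)(z_2-e_i)/\prod_{j\ne i}(e_i-e_j)$. Set
$$a(z)=\frac{z(z-\kappa)(z-1)}{1+\epsilon z},\qquad T=4a\,\partial_z^2+2a'\partial_z .$$
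Then
$$g=\frac{z_2-z_1}{4}\Big(\frac{dz_1^2}{a(z_1)}-\frac{dz_2^2}{a(z_2)}\Big),\qquad \Delta=\frac{T_2-T_1}{z_2-z_1}.$$
In the variable $t=\int_{e_2}^z dz/2\sqrt a$ we have $T=\partial_t^2$. The function $z(t)$ is even about the points $t_1\in\mathbb R$, $t_2=0$, $t_3\in i\mathbb R$ corresponding to $e_1,e_2,e_3$.

It is classical that $\Delta$ commutes with the smooth symmetric operator $(z_1T_2-z_2T_1)/(z_2-z_1)$. Diagonalizing both, along with the coordinate reflections, gives a real orthonormal eigenbasis $\phi_j=\text{const}\cdot X(z_1)X(z_2)$. Here
$$TX=(Ez-C)X,\tag{2.1}$$
$E=\lambda_j$ is the Laplace eigenvalue, and $X$ is even or odd about each $t_i$. Thus $X^2$ is holomorphic on $|z|<1/|\epsilon|$. We call the pairs $(E,C)$ of the nonconstant $\phi_j$ *nodes*. Multiplying (2.1) by $X$ and integrating over each of the two intervals shows that $c=C/E\in(0,1)$.

Products of solutions of (2.1) are annihilated by
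$$\mathcal L=\tfrac14\partial T-E\mathcal N+C\partial,\qquad \mathcal N=z\partial+\tfrac12 .$$
Both operators are skew for the pairing $\oint f_1f_2\,dz$.

Let $\sigma(c)$ be the constant Laurent coefficient of $h=(z^2(z-c)/a)^{1/2}$ on $\max(1,|c|)<|z|<1/|\epsilon|$. It is a holomorphic function of $(\epsilon,\epsilon c)$, and
$$\sigma=s_0(\epsilon c)+O(\epsilon),\qquad s_0(\gamma)=\sum_{n\ge0}\binom{1/2}{n}^2(-\gamma)^n=1-\frac\gamma4+\frac{\gamma^2}{64}-\cdots.\tag{2.2}$$

**Lemma 2.1.** *There are $\eta>0$ and $r_1\ge5$ as follows. Let $\ell\ge1$ be an integer, let $r\ge1$, and let $\epsilon,C\in\mathbb C$ satisfy $|\epsilon|r\le\eta$ and $|C|\le r\ell^2$. There are $E=E_\ell(C)$ and a solution $\Pi=\Pi_\ell(z;C)$ of $\mathcal L\Pi=0$ on $|z|<1/|\epsilon|$, independent of $r$ and holomorphic in $(z,C,\epsilon)$, such that for any $|z_*|\le1$:*

*(a) $E\,\sigma(C/E)^2=\ell(\ell+1)+O(\epsilon r)$.*

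*(b) $\|\Pi\|_r\le(Ar)^\ell$. If $|C|=r\ell^2$ and $r\ge r_1$, then $|\Pi(z_*)|\ge(r/A)^\ell$.*

*(c) For $r=r_1$ there are linear functionals $\alpha,\beta$, holomorphic in $(C,\epsilon)$, with*
$$\alpha\mathcal L=0,\quad\alpha(\mathcal N\Pi)=1,\quad\beta(\mathcal N\Pi)=0,\quad \beta(\mathcal LS)=S(z_*)\ \text{ whenever }\Pi(z_*)=0.$$
*They satisfy $|\beta(f)|\le A^\ell\|f\|_A$, and $|\alpha(f)|\le(A/R)^\ell\|f\|_R$ for $A\le R\le\eta/|\epsilon|$.*

*Proof.* Fix a large $r_0$, take $\eta$ small depending on it, and put $b=r_0r$. Write $\approx$ for equality up to a factor $1+O(1/r_0)$. For $|c|\le2r$ we have $h\approx1$ on $b/10\le|z|\le10b$. Define $\zeta\approx z$ by $d\log\zeta=\sigma^{-1}h\,d\log z$, where $\log(\zeta/z)$ has no constant Laurent coefficient. For $C=cE$, the substitution $Y=(z-c)^{1/4}X$ turns (2.1) into
$$4(\zeta\partial_\zeta)^2Y=(E\sigma^2+\tfrac14+V)Y,\tag{2.3}$$
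where $V=O(1/r_0)$ is single-valued and independent of $E$.

Put $Y=\zeta^{(2k+1)/4}y$ with $k\in\mathbb Z$, and let $y=\sum y_n\zeta^n$ lie in the algebra of Laurent series converging absolutely on $b\le|\zeta|\le4b$. Then $E\sigma^2$ must be an eigenvalue of $\operatorname{diag}\big((k+2n)(k+2n+1)\big)-V$. The diagonal entries are distinct integers, so the spectrum consists of one simple eigenvalue near each of them. Let $\mu_k$ be the one near $k(k+1)$. Its eigenvector with $y_0=1$ satisfies $y\approx1$, and by uniqueness neither depends on $r$.

The Floquet multipliers of (2.3) are reciprocal, so $\mu_k=\mu_{-k-1}$. If $\epsilon=0$ then $V=O(1/\zeta)$, and letting $r\to\infty$ gives $\mu_\ell=\ell(\ell+1)$. By the Schwarz lemma, $\mu_\ell=\ell(\ell+1)+O(\epsilon r)$ in general. Set $E=\mu_\ell/\sigma^2$ and solve $C=cE$ for $c$. This gives (a), together with a basis of solutions of $\mathcal LS=0$ on the annulus:
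$$S_+\approx\zeta^\ell,\qquad S_0\approx\zeta^{-1/2},\qquad S_-\approx\zeta^{-\ell-1}.$$

Let $S$ be holomorphic on $|z|\le8b$. Write its 2-jet at $\zeta=b$ as that of $\tau_+S_++\tau_0S_0+\tau_-S_-$. By Gronwall's inequality in the variable $\log z$, the two functions differ by at most $A^\ell\|\mathcal LS\|_{8b}$ on the annulus, for up to two circuits. Since $S$ is single-valued and $S_0$ changes sign, $\tau_0S_0$ obeys the same bound. The maximum principle $\max_{|\zeta|=b}|S|\le\max_{|\zeta|=4b}|S|$ then bounds $\tau_-$, and we get
$$\|S\|_{3b}\le A^\ell\big(\|\mathcal LS\|_{8b}+|\tau_+(S)|\,b^\ell\big).\tag{2.4}$$

As a map from holomorphic $C^3$ functions to holomorphic $C^0$ functions on this closed disc, $\mathcal L$ is a compact perturbation of $a\partial^3$. Its index is $3-3=0$. The functional $f\mapsto\oint S_-f\,dz$ kills its range. This functional is nonzero, since $S_-$ does not extend holomorphically inside. By (2.4), the kernel is therefore spanned by a unique $\Pi=S_++\tau_-S_-$, and $\|\Pi\|_{3b}\le(Ab)^\ell$. Moreover
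$$\frac1{2\pi i}\oint S_-\mathcal N\Pi\,dz=\frac1{2\pi i}\oint S_-\mathcal NS_+\,dz\approx\ell+\tfrac12 .$$
Normalizing the functional gives $\alpha$, and moving the contour outward gives its bound. Define $\beta(f)=S(z_*)$, where $\mathcal LS=f-\alpha(f)\mathcal N\Pi$ and $\tau_+(S)=0$. Then $\beta(\mathcal LS)=S(z_*)-\tau_+(S)\Pi(z_*)$, and (2.4) completes (c). Dependence on parameters is holomorphic because the Fredholm family has constant nullity.

For the lower bound in (b), put $\mathcal R_ES=\int_{z_*}^z(E\mathcal NS-\frac14(TS)')$. Then $\Pi=\Pi(z_*)+C^{-1}\mathcal R_E\Pi$. Iteration and Cauchy's estimates on $n$ nested discs give, for $1\le\varrho\le\eta/|\epsilon|$,
$$\Pi=\Pi(z_*)\sum_{i<n}C^{-i}\mathcal R_E^i1+C^{-n}\mathcal R_E^n\Pi,\qquad\|\mathcal R_E^nS\|_\varrho\le\big(A\varrho(|E|+n^2)\big)^n\|S\|_{2\varrho}.\tag{2.5}$$
The coefficient of $\zeta^{2\ell+1}$ in $\Pi/S_-$ is $\approx1$, so $\|\Pi\|_{2b}\ge b^\ell/2$. By the three circles theorem, $\|\Pi\|_{2\varrho}\le A^\ell\|\Pi\|_\varrho$ for all $\varrho\le b$. In (2.5) take $n=\ell$, and take $\varrho$ to be a small fixed multiple of $r$. The last term is absorbed, leaving $|\Pi(z_*)|\ge\frac14\|\Pi\|_\varrho\ge(r/A)^\ell$. ∎

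By (a), (2.2) and Cauchy's estimates,
$$E_\ell(C)=\ell(\ell+1)(1+O(\epsilon)),\qquad E_\ell'(C)=\tfrac\epsilon2\big(1+O(|\epsilon|+\ell^{-2})\big)\qquad(|C|\le3\ell^2).\tag{2.6}$$

**Lemma 2.2.** *Let $\epsilon$ be real and small. Every node lies on exactly one curve $E=E_\ell(C)$, and we call $\ell$ its level. There are $2\ell+1$ nodes of level $\ell$, with distinct $C_j\in[0,3\ell^2]$. There is a holomorphic function $w_\ell$, bounded by $A^\ell$ on $|C|\le5\ell^2$, such that at each of them*
$$\Pi\otimes\Pi=w_\ell(C_j)\prod_{i\ne j}\frac{C_j-C_i}{\ell^2}\;\phi_j^2 .$$

*Proof.* At a node, $X$ has monodromy $\pm1$ on the annulus, so it is one of the Floquet solutions above: $X^2\approx\text{const}\cdot\zeta^\ell$. Here $\ell\ge0$ because $X^2$ is holomorphic inside, and $\ell\ne0$ because $E>1$. Thus $X^2$ is a multiple of $\Pi_\ell$, and $C_j$ determines $\phi_j$ up to sign. Levels pass to limits of eigenbases, so the number of nodes of level $\ell$ is independent of $\epsilon$. For $\epsilon=0$ it is $2\ell+1$.

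Let $X_0,X_1$ solve (2.1) with Cauchy data $(1,0)$, $(0,1)$ at $t=0$. Put $U^k_i=(X_k\partial_tX_k)(t_i)$ and $\mathcal D=U^0_1U^1_3-U^0_3U^1_1$. In this basis, reflection about $t_2$ is $\operatorname{diag}(1,-1)$. Reflection about $t_i$, $i=1,3$, is traceless with off-diagonal entries $2U_i^1$ and $-2U_i^0$. Hence $\pm4\mathcal D$ is the trace of the monodromy around $|z|=2$. By Gronwall's and Cauchy's inequalities, $|\partial_E\mathcal D|\le A^\ell$.

Along the curve write $\Pi=d_0X_0^2+d_1X_1^2$. The coefficients are holomorphic in $C$ and bounded by $A^\ell$. Since $\Pi$ is even about $t_i$,
$$d_0U_i^0+d_1U_i^1=0\qquad(i=1,3).$$
At a node $X=X_k$ for some $k$, and $d_{1-k}=0$. Let $p_i=\pm1$ be the parity of $X$ about $t_i$, so that $p_1p_2p_3=(-1)^\ell$. The Lagrange identity gives
$$dU_i^k=p_i\int_0^{t_i}(z\,dE-dC)X^2dt .$$
So the Jacobian of $(U^k_1,U^k_3)$ with respect to $(E,C)$ is $p_1p_3\iint(z_2-z_1)X^2\otimes X^2$. Differentiating the relation between $d_0$ and $d_1$ along the curve shows that this Jacobian also equals $-p_2\,d_{1-k}'\,\partial_E\mathcal D/d_k$. Therefore
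$$\iint(z_2-z_1)\,\Pi\otimes\Pi=-(-1)^\ell(d_0d_1)'\,\partial_E\mathcal D .$$
The left side is a universal constant times $\int\Pi\otimes\Pi\,dA_g$, which is the ratio of $\Pi\otimes\Pi$ to $\phi_j^2$. It remains to divide $d_0d_1$ by $\prod_i(C-C_i)/\ell^2$ and apply the maximum principle. ∎

## 3. Expansion in squares of eigenfunctions

Let $\mathcal O_R$ be the space of symmetric functions $G(z_1,z_2)$ holomorphic near the closed bidisc of radius $R$. They define functions on $S^2$. For a continuous density $u$ on $S^2$, write $\langle u,G\rangle=\int Gu$ and set
$$\|u\|_R^*=\sup_{G\in\mathcal O_R,\ \|G\|_R\le1}|\langle u,G\rangle|,\qquad F_\ell(C)=\langle u,\Pi_\ell\otimes\Pi_\ell\rangle,\qquad M_\ell=\max_{|C|\le4r_1\ell^2}|F_\ell|.$$

**Theorem 3.1.** *If $A\le R\le\eta/|\epsilon|$, then $\|u\|^*_R\le R^2\sum_{\ell\ge1}(A/R)^\ell M_\ell$.*

*Proof.* At $\epsilon=0$, Lemma 2.1(b) shows that $\Pi_\ell$ is a polynomial of degree $\ell$ in each of $z$ and $C$. For $z_*=e_1$, the polynomial $\Pi_\ell(z_*;\cdot)$ has $\ell$ distinct roots, coming from the harmonics odd in $x_1$. Thus for all but countably many $z_*$ its roots are simple for every $\ell$.

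Choose three such points in $[-1,1]$, at mutual distance at least $\frac12$. The constant $1$ is a bounded linear combination of the three products $(z_1-z_*)(z_2-z_*)$. It therefore suffices to fix $z_*$ and show that every $G\in\mathcal O_R$ vanishing on $z_1=z_*$ satisfies
$$G=\mathcal P_\epsilon G:=\sum_{\ell\ge1}\frac1{2\pi i}\oint_{|C|=r_1\ell^2}\frac{(\alpha\otimes\beta)(\mathcal BG)}{\Pi_\ell(z_*;C)}\;\Pi_\ell\otimes\Pi_\ell\,dC,\tag{3.1}$$
where $\mathcal B=\partial\otimes\mathcal N-\mathcal N\otimes\partial$. By Lemma 2.1, the $\ell$-th term is bounded on the unit bidisc by $(A/R)^\ell\|G\|_R$. It is holomorphic in $|\epsilon|\le\eta/R$.

Let $\epsilon$ be so small that the zeros of $\Pi_\ell(z_*;\cdot)$ are still simple, and consider one of them. Differentiating $\mathcal L\Pi=0$ in $C$ gives $\mathcal L\dot\Pi=E_\ell'\mathcal N\Pi-\partial\Pi$. Applying $\beta$, we find
$$(\alpha\otimes\beta)\mathcal B(\Pi\otimes\Pi)=-\beta(\partial\Pi)=\dot\Pi(z_*).$$
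Let $\tilde\Pi$ belong to a different zero $(\tilde E,\tilde C)$, of any level. Both $\alpha$ and $\beta$ annihilate
$$\mathcal L\tilde\Pi=(\tilde E-E)\mathcal N\tilde\Pi-(\tilde C-C)\partial\tilde\Pi,$$
so $(\alpha\otimes\beta)\mathcal B(\tilde\Pi\otimes\tilde\Pi)=0$.

Each zero at $\epsilon=0$ continues holomorphically for small $\epsilon$; write $W(\epsilon)$ for the corresponding $\Pi\otimes\Pi$. The residue theorem, with analytic continuation in $\epsilon$ in each term of (3.1), gives $\mathcal P_\epsilon W(\epsilon)=W(\epsilon)$.

Let $\mathcal V$ be the space of symmetric polynomials vanishing on $z_1=z_*$. The $W(0)$ of level at most $n$ are independent, by the biorthogonality just proved, and there are $n(n+1)/2$ of them. They are thus a basis for the elements of $\mathcal V$ of degree at most $n$ in each variable. The Taylor coefficients $W_i$ of $W(\epsilon)$ also lie in $\mathcal V$: by Lemma 2.1(b) and Cauchy's estimate on $|\epsilon|=\eta/r$, they are entire with polynomial growth.

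Suppose $(\mathcal P_\epsilon-I)G=O(\epsilon^N)$ for each $G\in\mathcal V$, as is trivially true for $N=0$. Then
$$(\mathcal P_\epsilon-I)W(0)=-\sum_{i=1}^N\epsilon^i(\mathcal P_\epsilon-I)W_i+O(\epsilon^{N+1})=O(\epsilon^{N+1}).$$
By induction and holomorphy, $\mathcal P_\epsilon=I$ on $\mathcal V$. Polynomial approximation gives (3.1). ∎

## 4. Collisions of eigenvalues

Call a node of level $k$ *crowded* if its eigenvalue is within $2^{-k}$ of an eigenvalue of another level.

**Theorem 4.1.** *Let $\theta>0$. If $\epsilon$ is real and sufficiently small, then for all $\kappa\in(0,\frac12]$ and $L\ge1$, at most $\theta L^2$ nodes with level in $[L,2L)$ are crowded.*

*Proof.* Suppose this fails along a sequence with $\epsilon\to0$ and $\kappa\to\kappa_0$. We pass to subsequences freely, and constants may now depend on the sequence. By (2.6), $L|\epsilon|\ge1/A$, and colliding nodes have levels with ratio tending to $1$.

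*Step 1: reduction to lattice points.* The function $E_k(C)z-C$ decreases strictly with $C$. By Sturm's theory, at most four nodes of a given level have the same number of zeros in $(e_1,e_2)$. This number is
$$\frac{\sqrt E}{\pi}\int_{e_1}^{e_2}\sqrt{(c-z)_+}\,\frac{dz}{2\sqrt a}+o(L).$$
So each level has at most $A\sqrt\tau L+o(L)$ nodes with $|c-\kappa|<\tau$. Call these singular and the others regular.

A regular node has $\pm(c-\kappa)\ge\tau$, and the minus sign occurs only if $\kappa_0>0$. On $I_+=[e_1,e_2]$ or $I_-=[e_2,e_3]$ respectively, (2.1) is a Hill equation in $t$ without turning points, and $X$ is periodic or antiperiodic. The standard WKB expansions for this equation and for (2.3) give, with $\nu$ a positive integer,
$$\nu^2=E\,J_\pm(c)+O(L^{-\infty}),\qquad \ell+\tfrac12=\sqrt E\,s(\epsilon c)+O(L^{-\infty}),\tag{4.1}$$
where
$$\sqrt{J_\pm}\sim\frac1\pi\int_{I_\pm}\sqrt{\frac{c-z}{a}}\,dz+\sum_{k\ge1}E^{-k}J_{\pm,k}(c),\qquad s(\epsilon c)\sim\sigma(c)+\sum_{k\ge1}E^{-k}\sigma_k(c).$$
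The coefficients are holomorphic. Like $\sigma$, each $\sigma_k$ is a holomorphic function of $(\epsilon,\epsilon c)$ near the origin, so $s\to s_0$ on a fixed disc. We truncate the series at an order tending to infinity so slowly that every limit used below, valid for each fixed order, remains valid.

Since $\nu$ is twice a zero count up to $O(1)$, each value of $\nu$ occurs $O(1)$ times in each level. By (2.6) and (4.1), $O(1)$ regular nodes of one level lie within $2^{-L}$ of a given eigenvalue. Consequently, apart from $O(1)$ exceptions for each singular node, every regular crowded node is within $2^{1-L}$ of a regular node of another level.

Fix $\tau$ small. We obtain a level $\ell\in[L,2L)$ with at least $\ell/A$ distinct values of $\nu$, each having a regular partner with labels $(\ell',\nu')$, $\ell'\neq\ell$. We may assume that the two signs $\pm$ are the same for all these pairs, and we denote the corresponding functions by $J,\tilde J$.

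Put $x=\nu/\ell$, $y=\nu'/\ell$, $n=\ell'-\ell$ and $\varpi=E/\ell^2$. The equations
$$1+\tfrac1{2\ell}=\sqrt\varpi\,s(\epsilon c),\quad x^2=\varpi J(c),\quad y^2=\varpi\tilde J(c'),\quad\Psi=\sqrt\varpi\,\frac{s(\epsilon c')-s(\epsilon c)}{\epsilon}\tag{4.2}$$
define a holomorphic function $\Psi(x,y)$ near a fixed compact rectangle in $(0,\infty)^2$. Our integer triples $(\nu,\nu',n)$ satisfy
$$n=\epsilon\ell\,\Psi(x,y)+O(\ell^{-\infty}),\qquad n\ne0.\tag{4.3}$$
Furthermore $\Psi\to\Psi_0=\frac14(H(x)-\tilde H(y))$, where $H,\tilde H$ are the inverses of the limits of $\sqrt J,\sqrt{\tilde J}$. If the two signs agree, then $\Psi$ vanishes on the diagonal, so $\nu\ne\nu'$.

Suppose $\kappa_0>0$. The limit of $\sqrt{J_+}$ is increasing and strictly concave on $(\kappa_0,\infty)$, and it is asymptotic to a multiple of $\sqrt c$. As $c\downarrow\kappa_0$, its first two derivatives are of orders $\log\frac1{c-\kappa_0}$ and $\frac{-1}{c-\kappa_0}$. So its inverse $H_+$ is transcendental and analytic on a half-line $(x_+,\infty)$. Also $H_+''$ is positive, blows up at $x_+$, and has a finite positive limit at infinity. The same holds for $-H_-$.

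*Step 2: transcendence.* Let $P$ be a sequence of nonzero polynomials of bounded degree whose largest coefficient has modulus $1$, and let $f=P(x,y,\Psi(x,y))$. We claim that $\gamma f\to f_0\not\equiv0$ on a complex neighbourhood of the rectangle, for some factors $1/A\le\gamma\le\ell^{O(1)}$. If $\kappa_0>0$, we can take $\gamma=1$, since $\Psi_0$ is transcendental.

Let $\kappa_0=0$, and put $\varsigma=\max(|\epsilon|,\kappa)\ge1/(A\ell)$. On $I_+$, all $t$-derivatives of $z$ are $O(\kappa)$. The WKB density for $J_{+,k}$ is $(c-z)^{1/2-k}$ times a polynomial without constant term in the quantities $\partial_t^iz/(c-z)$. Its linear part becomes quadratic after an integration by parts. Hence
$$J_{+,k}(c)/\sqrt c=O(\kappa^2|c|^{-2-k})\qquad(|c|\ge2\kappa).\tag{4.4}$$
Thus $J/c$ and $s$ are close to $1$ for $A\varsigma\le|c|\le1/(A\varsigma)$. By (4.2), $\Psi$ extends holomorphically to the region where $|x|^2$ and $|y|^2$ lie in such a range, and it is $O(1/\varsigma)$ there.

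We now rescale, distinguishing two cases.

- If $\varsigma=|\epsilon|$, use $\xi=\epsilon x^2$ and $\xi'=\epsilon y^2$. Then $\epsilon\Psi\to s_0(\xi's_0(\omega)^2)/s_0(\omega)-1$, where $\xi=\omega/s_0(\omega)^2$.
- If $\varsigma=\kappa$, use $\xi=x^2/\kappa$ and $\xi'=y^2/\kappa$. Then $\Psi/\kappa\to\frac14(H_*(\xi)-H_*(\xi'))$, where $H_*$ inverts $\big(\frac2\pi\int_0^{\pi/2}\sqrt{c-\sin^2\vartheta}\,d\vartheta\big)^2$.

Both limits are transcendental, since $s_0$ and this elliptic integral have logarithmic singularities. After we rescale and renormalize $P$, the function $f$ therefore has a nonzero limit on a product of annuli. So some Laurent coefficient $f_{pq}$ in the variables $(x,y)$ is at least $\varsigma^{O(1)}$ in modulus. All of them satisfy $|f_{pq}|\le\varsigma^{-O(1)}(A\varsigma)^{(|p|+|q|)/2}$. Divided by the largest one, $f$ converges to a nonzero Laurent polynomial. This proves the claim.

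*Step 3: the determinant method.* Put $\varrho=\ell^{-1/20}$. Some square of side $\varrho$ contains the points $(x,y)$ of at least $\ell^{9/10}/A$ of our triples. Keep only these. The squares converge to a point $p_0$.

Evaluate the $N=\binom{d+3}3$ monomials of degree at most $d$ at any $N$ of the triples. The determinant is an integer. Substitute (4.3) and expand in Taylor series in two variables. As there are only $i+1$ monomials of degree $i$, the determinant is
$$O\big(\ell^{dN}\varrho^{N^{3/2}/A}\big)+O(\ell^{-\infty}),$$
with $A$ absolute. For a large fixed $d$ it must vanish. So a polynomial $P(x,y,n/\epsilon\ell)$ of degree at most $d$ vanishes at all the triples. With $f$ as in Step 2, $\gamma f=O(\ell^{-\infty})$ at our points.

Choose affine coordinates $(v,v')$, centred in the square, such that $f_0$ has finite order $\mu$ at $p_0$ in the $v'$-direction. Divide by $\gamma f$, using the Weierstrass division theorem on a fixed polydisc; the bounds are uniform because $\gamma f\to f_0$. At our points, every bounded holomorphic function then equals $\sum_{i<\mu}v'^{\,i}\varphi_i(v)+O(\ell^{-\infty})$, with bounded holomorphic $\varphi_i$.

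Now only $\mu$ monomials involve each power of $v$. So the determinant formed from the $N'=\binom{d'+2}2$ monomials of degree at most $d'$ in $(\nu,\nu')$ is
$$O\big(\ell^{d'N'}\varrho^{N'^2/(A\mu)}\big)+O(\ell^{-\infty}).$$
It vanishes for large fixed $d'$. The same holds with $(\nu,n)$ in place of $(\nu,\nu')$. Thus both projections of our triples lie on plane curves of bounded degree.

By [BP], an irreducible curve of bounded degree which is not a line has $O(\ell^{2/3})$ integer points in a square of side $O(\ell)$. Hence at least $\ell^{9/10}/A$ of the triples lie on one line in $\mathbb R^3$.

*Step 4: there is no such line.* Parametrize the projection of this line to the $(x,y)$-plane by arclength $v$, starting at one of our points. The points are $1/\ell$-separated and tend to $p_0$. By (4.3), the divided differences of $\Psi$ along them, of any fixed order at least $2$, are $O(\ell^{-\infty})$. This gives the following principle.

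$(*)$ *Let $q(v)$ be polynomials of degree at most $m$, where $m\ge1$, and let $\gamma\le\ell^{O(1)}$. If $\gamma(\Psi-q)$ converges uniformly on a complex disc about $v=0$, its limit is a polynomial of degree at most $m$.*

When the two signs agree, $\iota(v)=x-y$ is affine and its coefficient norm satisfies $\|\iota\|\ge1/\ell$. Let $\iota_0\ne0$ be the limit of $\iota/\|\iota\|$.

Suppose $\kappa_0>0$. By $(*)$, $\Psi_0$ is affine on the limit line. Since $H''$ and $\tilde H''$ never vanish, this line is $y=b_0x+b_1$ with $b_0\neq0$, and
$$H''(x)=b_0^2\,\tilde H''(b_0x+b_1).$$
The signs of $H_\pm''$ force $H=\tilde H$. Continue the identity analytically along the real axis. Both sides must blow up together, so $b_0>0$ and $x\mapsto b_0x+b_1$ fixes the endpoint $x_\pm$. Letting $x\to\infty$ gives $b_0=1$. The limit line is thus the diagonal. There $\Psi/\|\iota\|\to\frac14\iota_0H'(x)$, which is affine by $(*)$. This contradicts the transcendence of $H$.

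Suppose $\kappa_0=0$. The variance of $z(t)$ over $I_+$ is asymptotic to $\kappa^2/8$. Together with (4.4), this gives
$$J(c)=b_0\Big(c-b_1-\frac{\kappa^2}{32c}+o(\kappa^2)\Big)$$
near the relevant values of $c$, with constants $b_0\to1$ and $b_1\to0$. By (4.2), $\Psi/(x^2-y^2)=-s[\epsilon c,\epsilon c']/(\sqrt\varpi\,J[c,c'])$, where brackets denote divided differences. Using (2.2), we obtain
$$\Psi=b_2(x^2-y^2)\Big(1-\frac{\epsilon(5x^2+y^2)}{16}-\frac{\kappa^2}{32x^2y^2}+o(|\epsilon|+\kappa^2)\Big),\qquad b_2\to\tfrac14 .$$

Apply $(*)$ to $\Psi/\|\iota\|$. We find that $\iota_0\cdot(x+y)$ is affine on the limit line. If $\iota_0$ is constant, the line has slope $1$. Otherwise $x+y$ is constant, and the slope is $-1$. In both cases the product has degree exactly one.

Now apply $(*)$ with $q=b_2(x^2-y^2)$ and $1/\gamma=\|\iota\|(|\epsilon|+\kappa^2)$. For some $(B_1,B_2)\ne(0,0)$, the function
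$$\iota_0\cdot(x+y)\big(B_1(5x^2+y^2)+B_2x^{-2}y^{-2}\big)$$
is a polynomial of degree at most two on the limit line. But it grows like $v^3$ if $B_1\ne0$, and otherwise it is nonzero and tends to zero at infinity. This contradiction completes the proof. ∎

## 5. Inverse spectral results for ellipsoids

For a continuous density $u$, put
$$\delta_k(u)=\sup_\chi\Big|\sum_j\chi(\lambda_j)\langle u,\phi_j^2\rangle\Big|,\qquad\delta(u)=\sum_{k\ge1}2^{-k}\delta_k(u),$$
where $\chi$ ranges over the $1$-Lipschitz functions supported in $[1,3k^2]$. Let $\delta'(u)$ be the maximum of $|\langle u,\phi^2\rangle|$ over real normalized eigenfunctions with eigenvalue $\lambda_1$, $\lambda_2$ or $\lambda_3$. From now on $\epsilon$ is real and nonzero.

**Theorem 5.1.** *There are constants $R$ and $A$ such that, for all small $\epsilon$ and all $\kappa\in[0,\frac12]$,*
$$\|u\|_R^*\le A|\epsilon|^{-1}\delta(u),\qquad|\langle u,z_1+z_2\rangle|\le A\big(\delta(u)+\delta'(u)\big).$$

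*Proof.* First let $\kappa>0$. By (2.6), fix an integer $m\ge12$ such that $|E_k'|\ge|\epsilon|/4$ on $[0,3k^2]$ for all $k\ge m$. Constants may depend on $m$. We choose $R$ large, and then $\epsilon$ small.

Fix $\ell\ge1$. By Theorem 4.1 with $\theta=1/(8m)$, at least $6\ell$ of the levels $k\in[m\ell,2m\ell)$ have at most $\ell/4$ crowded nodes. Select $6\ell$ of these and call them good.

*Interpolation within a good level.* Let $\omega(C)$ and $\omega_1(C)$ be the products of $(C-C_j)/k^2$ over the uncrowded and the crowded nodes of level $k$. By Lemma 2.2, the Lagrange interpolant of $F_k$ at the uncrowded nodes takes at $C$ the value
$$\sum_{j\text{ of level }k}p(C_j)\langle u,\phi_j^2\rangle,\qquad p(C')=k^2w_k(C')\,\omega_1(C')\,\frac{\omega(C)-\omega(C')}{C-C'} .$$
For $|C|\le4r_1k^2$, the function $p$ and its derivative are at most $A^k$ on $[0,3k^2]$, and $p$ vanishes at the crowded nodes.

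Define $\chi(\lambda_j)=p(C_j)$ on level $k$, and $\chi=0$ on the rest of the spectrum and off $(1,3k^2)$. This is well defined and has Lipschitz constant at most $A^k/|\epsilon|$. Extending $\chi$ piecewise linearly, we bound the interpolant by $A^k\delta_k(u)/|\epsilon|$.

On $|C|=R^2k^2$, Lemma 2.1(b) gives $|F_k|\le(AR^2)^{2k}\|u\|_R^*$. Since $\deg\omega\ge2k+1-\ell/4$, Hermite's remainder formula on this circle yields
$$M_k\le A^\ell\big(|\epsilon|^{-1}\delta_{2m\ell}(u)+R^{\ell/2-2}\|u\|_R^*\big).\tag{5.1}$$

*Interpolation between levels.* Let $k$ be either $\ell$ or a good level, and put $d_k(C)=\Pi_k(0;C)$. On the circle $|C|=R^2\ell^2$, Lemma 2.1(b) gives $\|\Pi_k/d_k\|_{2R}\le A^\ell$. Apply (2.5) with $z_*=0$, $\varrho=R$ and $n=6\ell$. We obtain
$$\frac{F_k(C)}{d_k(C)^2}=q(E_k(C),C)+O(A^\ell R^{-6\ell}\|u\|^*_R),$$
where
$$q(E,C)=\sum_{i+j<6\ell}C^{-i-j}\langle u,\mathcal R_E^i1\otimes\mathcal R_E^j1\rangle .$$
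The point is that $q$ is independent of $k$ and is a polynomial in $E$ of degree less than $6\ell$. Hence $q(E_\ell)=\sum L_k(C)\,q(E_k)$, summed over the good levels, with Lagrange weights $L_k$.

By Lemma 2.1(a), good levels satisfy $|E_k(C)-E_{k'}(C)|\ge\ell|k-k'|$ on the whole disc $|C|\le R^2\ell^2$. So the $L_k$ are holomorphic there, and bounded by $(A\ell)^{6\ell-1}/(3\ell-1)!^2\le A^\ell$. On the boundary circle, therefore,
$$F_\ell=\sum_{k\text{ good}}L_k\frac{d_\ell^2}{d_k^2}F_k+O(A^\ell R^{-2\ell}\|u\|_R^*).$$

Insert this in Cauchy's formula for $F_\ell$. In the main term, shrink the contour to $|C|=4m^2r_1\ell^2$; by Lemma 2.1(b) no zero of any $d_k$ is crossed. On the new contour, $|F_k|\le M_k$ and $|d_\ell/d_k|\le A^\ell$. Thus (5.1) holds for $M_\ell$ as well, with a larger $A$.

Theorem 3.1 now gives
$$\|u\|_R^*\le\frac{R^2}{|\epsilon|}\sum_{\ell\ge1}\Big(\frac AR\Big)^\ell\delta_{2m\ell}(u)+\|u\|_R^*\sum_{\ell\ge1}\Big(\frac A{\sqrt R}\Big)^\ell .$$
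For large $R$ the last term is absorbed. This proves the first inequality, and we fix $R$.

At $\epsilon=0$ one computes $\Pi_1=z+C-1-\kappa$. So the interpolant of $\Pi_1\otimes\Pi_1$ at the three nodes of level one equals
$$(z_1+C-1-\kappa)(z_2+C-1-\kappa)+O(\epsilon)$$
in $\mathcal O_R$, by Hermite's formula. By Lemma 2.2 it is also a combination of $\phi_1^2,\phi_2^2,\phi_3^2$ with bounded coefficients. Extracting $z_1+z_2$ from the coefficients of this polynomial in $C$, we get
$$|\langle u,z_1+z_2\rangle|\le A\delta'(u)+A|\epsilon|\,\|u\|_R^*,$$
and the second inequality follows.

Finally, fix $\epsilon$, $u$ and a test function $G$, and let $\kappa\to0$. The functions $z_1+z_2$ and $z_1z_2$ on $S^2$ converge, as do the eigenvalues and a subsequence of the eigenbases. Also $\delta_k(u)=O(k^4)$ uniformly. Both inequalities therefore persist at $\kappa=0$. ∎

*Proof of Theorem 1.3.* Let $(M,g')$ be isospectral to $g$. By the heat trace, $M$ is a connected surface with the same area, Euler characteristic and $\int K^2$. So $M$ is a sphere. If $\epsilon=0$, its curvature is constant and we are done.

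Let $g_0$ be the round metric, with Laplacian $\Delta_0$ and area form $dA_0$. By uniformization and Hersch's lemma [H], we may write $g=\rho g_0$ and $g'=\rho'g_0$, where $\rho$ and $\rho'$ are orthogonal to the linear functions.

*Both factors tend to $1$ in $H^2$ as $\epsilon\to0$.* For this paragraph only, rescale to area $4\pi$. Write either factor as $e^{2\varphi}$, and let a bar denote the round average. Polyakov's formula [OPS] reads
$$\overline{|\nabla\varphi|^2}+2\bar\varphi=-3\log(\det\Delta/\det\Delta_0).$$
The right side is spectral, and it tends to zero because $g\to g_0$ smoothly. For factors of area $4\pi$ orthogonal to the linear functions, [GM] gives $\frac12\overline{|\nabla\varphi|^2}+2\bar\varphi\ge0$. So $\varphi\to0$ in $H^1$, and the Moser–Trudinger inequality gives $e^\varphi\to1$ in every $L^p$, $p<\infty$.

The quantity $\int(K-1)^2dA$ is also spectral and tends to zero. Hence
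$$\Delta_0\varphi=(K-1)e^{2\varphi}+e^{2\varphi}-1$$
tends to zero in $L^{3/2}$. It follows that $\varphi\to0$ uniformly, and then in $H^2$.

*The spectral pairings are quadratically small.* Put $D=\rho'-\rho$ and $u=D\,dA_0$. On $H^1/\mathbb R$ with the Dirichlet inner product, let $\mathcal G_\rho$ be the compact operator with quadratic form
$$\int\rho\phi^2-\Big(\int\rho\phi\Big)^2\Big/\int\rho .$$
Its eigenvalues are $\gamma_j=1/\lambda_j$, with unit eigenvectors $f_j=\phi_j/\sqrt{\lambda_j}$. The difference $B=\mathcal G_{\rho'}-\mathcal G_\rho$ satisfies
$$\|B\|\le A\|D\|_\infty,\qquad\langle Bf_j,f_j\rangle=\gamma_j\big(\langle u,\phi_j^2\rangle+O(\|D\|_\infty^2)\big).\tag{5.2}$$

Let $Q_\rho$ be the spectral projection onto the three largest eigenvalues. The map $U_\rho=Q_\rho(Q_1Q_\rho Q_1)^{-1/2}$ carries the linear functions isometrically onto its range. It is Lipschitz in $\rho\in C^0$ and equivariant under rotations.

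The symmetric $3\times3$ matrices $U_\rho^*\mathcal G_\rho U_\rho$ and $U_{\rho'}^*\mathcal G_{\rho'}U_{\rho'}$ have the same eigenvalues. We rotate $\rho'$ so that they are equal. Each unit eigenvector $f$ of $\mathcal G_\rho$ in the range of $Q_\rho$ is then within $A\|D\|_\infty$ of an eigenvector $f'$ of $\mathcal G_{\rho'}$ with the same eigenvalue. Since $\langle Bf,f'\rangle=0$, (5.2) gives $\delta'(u)\le A\|D\|_\infty^2$.

Next let $f_i'$ be an orthonormal eigenbasis of $\mathcal G_{\rho'}$, and put $p_{ij}=\langle f'_i,f_j\rangle^2$. This matrix is doubly stochastic, and $\sum_ip_{ij}(\gamma_i-\gamma_j)=\langle Bf_j,f_j\rangle$. The row and column sums of $p_{ij}(\gamma_i-\gamma_j)^2$ are at most $\|B\|^2$.

Given $\chi$ as in the definition of $\delta_k$, let $\Theta(\gamma)=\int_0^\gamma\chi(1/s)\,ds/s$. Then $|\Theta''|\le Ak^6$, and $\Theta$ and $\Theta'$ vanish at all but $Ak^2$ of the $\gamma_j$. Taylor expansion about $\gamma_j$ in the identity
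$$\sum_{i,j}p_{ij}\big(\Theta(\gamma_i)-\Theta(\gamma_j)\big)=0,$$
combined with (5.2), gives $\delta_k(u)\le Ak^8\|D\|_\infty^2$. Thus $\delta(u)\le A\|D\|_\infty^2$.

*Conclusion.* The curvature of the ellipsoid is
$$K=\frac{\prod_i(1+\epsilon e_i)}{(1+\epsilon z_1)^2(1+\epsilon z_2)^2}.$$
Since $\Delta(z_1+z_2)=6(z_1+z_2)-4(1+\kappa)+O(\epsilon)$, we have in $\mathcal O_R$
$$\Delta K-K^2=\text{const}-8\epsilon(z_1+z_2)+O(\epsilon^2).$$
As $\int u=0$, Theorem 5.1 yields
$$|\langle u,\Delta K-K^2\rangle|\le A|\epsilon|\,\|D\|_\infty^2.\tag{5.3}$$

The functional $\rho\mapsto\int(K-1)^2dA$ is smooth near $1$ in $H^2$. Its first variation in the direction $D$ is $\langle u,\Delta K-K^2\rangle$, and its Hessian at $1$ is $\frac12\|(\Delta_0-2)D\|_{L^2}^2$. It takes the same value at $\rho$ and $\rho'$, so
$$0=\langle u,\Delta K-K^2\rangle+\tfrac14\|(\Delta_0-2)D\|_{L^2}^2+o(1)\|D\|_{H^2}^2 .$$
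The function $D$ is orthogonal to the harmonics of degrees $0$ and $1$. Hence $\|D\|_\infty\le A\|D\|_{H^2}\le A\|(\Delta_0-2)D\|_{L^2}$. With (5.3), this gives $\|D\|_{H^2}^2\le o(1)\|D\|_{H^2}^2$ as $\epsilon\to0$, uniformly in $\kappa$ and $g'$. For small $\epsilon$ we conclude that $D=0$, so $g'$ is isometric to $g$. ∎

## References

[A] V. I. Arnold, *On an a priori estimate in the theory of hydrodynamical stability*, Amer. Math. Soc. Transl. (2) **79** (1969), 267–269.

[At] F. V. Atkinson, *Multiparameter eigenvalue problems*, Academic Press, New York, 1972.

[BN] G. Binyamini and D. Novikov, *The Pila–Wilkie theorem for subanalytic families: a complex analytic approach*, Compos. Math. **153** (2017), 2171–2194.

[BP] E. Bombieri and J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. **59** (1989), 337–357.

[B] G. Borg, *Eine Umkehrung der Sturm-Liouvilleschen Eigenwertaufgabe*, Acta Math. **78** (1946), 1–96.

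[BH] J. Brüning and E. Heintze, *Spektrale Starrheit gewisser Drehflächen*, Math. Ann. **269** (1984), 95–101.

[DMS] E. Dryden, D. Macedo and R. Sena-Dias, *Recovering $S^1$-invariant metrics on $S^2$ from the equivariant spectrum*, arXiv:1501.02830.

[GD] I. M. Gelfand and L. A. Dikii, *Asymptotic behaviour of the resolvent of Sturm–Liouville equations and the algebra of the Korteweg–de Vries equations*, Russian Math. Surveys **30** (1975), no. 5, 77–113.

[GM] C. Gui and A. Moradifam, *The sphere covering inequality and its applications*, Invent. Math. **214** (2018), 1169–1204.

[H] J. Hersch, *Quatre propriétés isopérimétriques de membranes sphériques homogènes*, C. R. Acad. Sci. Paris Sér. A **270** (1970), 1645–1648.

[HZ] H. Hezari and S. Zelditch, *One can hear the shape of ellipses of small eccentricity*, Ann. of Math. (2) **196** (2022), 1083–1134.

[K] I. Koval, *Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse*, arXiv:2111.12171.

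[OPS] B. Osgood, R. Phillips and P. Sarnak, *Extremals of determinants of Laplacians*, J. Funct. Anal. **80** (1988), 148–211.

[PW] J. Pila and A. J. Wilkie, *The rational points of a definable set*, Duke Math. J. **133** (2006), 591–616.

[V] M.-F. Vignéras, *Variétés riemanniennes isospectrales et non isométriques*, Ann. of Math. (2) **112** (1980), 21–32.

[WW] E. T. Whittaker and G. N. Watson, *A course of modern analysis*, 4th ed., Cambridge University Press, 1927.

[Z] S. Zelditch, *The inverse spectral problem for surfaces of revolution*, J. Differential Geom. **49** (1998), 207–264.
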